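\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{mathtools,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\epsilon}
\newcommand{\cH}{\mathcal H^{1/2}}
\newcommand{\dH}{\dot H^{1/2}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cC}{\mathcal C}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\ol}[1]{\overline{#1}}
\newcommand{\wh}[1]{\widehat{#1}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Exact log-log law for HW]{The exact log-log law for the mass-critical half-wave equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
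We determine the blow-up rate near the ground state $Q$ for the focusing half-wave equation on the line,
\[
i\partial_tu=|D|u-|u|^2u .
\]
For even data of negative energy whose mass is close to that of $Q$, we prove
\[
\lim_{t\uparrow T}\ \|u(t)\|_{\dot H^{1/2}}\left(\frac{T-t}{\log|\log(T-t)|}\right)^{1/2}=\frac{\|Q\|_{\dot H^{1/2}}}{\sqrt{2\pi}} .
\]
Kim, Kwon and Park obtained an upper bound of this order and conjectured that it is sharp. The lower bound and the constant are new. For arbitrary energy, we show that even blow-up solutions in the same mass range either obey this law or blow up at least as fast as $(T-t)^{-1}$.

The main step is to prove that the self-similar profile with parameter $b$ radiates mass at a rate comparable to $e^{-2\pi/b}$. This comes from a branch cut of $Q$ in the complex plane. The modulation analysis follows Merle and Rapha\"el and uses Park's spectral property.
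\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper concerns the \emph{focusing cubic half-wave equation on the line},
\begin{equation}\label{eq:HW}
i\partial_tu=|D|u-|u|^2u,\qquad u(0)=u_0\in H^{1/2}(\R),
\end{equation}
in which $|D|$ has symbol $|\xi|$. It is a basic model of critical collapse with nonlocal dispersion; see \cite{KLR} for its physical origins. Our aim is to find the exact rate at which its negative-energy solutions blow up.

Translations, phase rotations and the scaling $u\mapsto\lambda^{1/2}u(\lambda t,\lambda x)$ act on solutions. The flow conserves the mass and the energy,
\[
M(u)=\|u\|_{L^2}^2,\qquad E(u)=\tfrac12\|u\|_{\dH}^2-\tfrac14\|u\|_{L^4}^4,
\]
where $\|u\|_{\dH}=\||D|^{1/2}u\|_{L^2}$. The scaling leaves $M$ unchanged. The ground state is the positive even solution of
\[
|D|Q+Q-Q^3=0
\]
that optimizes the Gagliardo--Nirenberg inequality. Its uniqueness and nondegeneracy are due to Frank and Lenzmann \cite{FL}. No solution with $M(u)<M(Q)$ blows up.

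We recall what is known about blow-up. Krieger, Lenzmann and Rapha\"el \cite{KLR} constructed solutions of mass $M(Q)$ with $\|u(t)\|_{\dH}\sim(T-t)^{-1}$. Kim, Kwon and Park \cite{KKP1} found unstable solutions with this rate and slightly larger mass. Park \cite{Park} proved that even solutions of negative energy and mass close to $M(Q)$ blow up in finite time, with $\|u(t)\|_{\dH}\lesssim|\log(T-t)|^{1/4}(T-t)^{-1/2}$. The work closest to ours is \cite{KKP}, where Kim, Kwon and Park improved this to
\begin{equation}\label{eq:KKP}
\|u(t)\|_{\dH}\le C^*\left(\frac{\log|\log(T-t)|}{T-t}\right)^{1/2}
\end{equation}
with an unspecified constant $C^*$, and conjectured that this order is sharp. To our knowledge, even the self-similar rate $(T-t)^{-1/2}$ had not been excluded for these solutions. For other fractional dispersions, see \cite{Lan,Zhao}.

Our main theorem proves the conjecture and identifies the constant. We write $H^{1/2}_{\rm e}$ for the even functions in $H^{1/2}(\R)$.

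\begin{theorem}\label{thm:main}
There is $\alpha^*>0$ such that the following holds. Let $u_0\in H^{1/2}_{\rm e}$ satisfy
\[
M(u_0)<M(Q)+\alpha^*,\qquad E_0\coloneqq E(u_0)<0 .
\]
Then the solution of \eqref{eq:HW} blows up at a finite time $T$, and as $t\uparrow T$,
\begin{equation}\label{eq:law}
\|u(t)\|_{\dH}^2=\frac{\|Q\|_{\dH}^2}{2\pi}\cdot
\frac{\log|\log(T-t)|+O(\log\log|\log(T-t)|)}{T-t}.
\end{equation}
Moreover, there are $\lambda(t)>0$ and $\gamma(t)\in\R$ such that
\begin{equation}\label{eq:conv}
e^{-i\gamma(t)}\lambda(t)^{1/2}u(t,\lambda(t)\,\cdot)\to Q\quad\text{in }\dH\cap L^2_{\rm loc}.
\end{equation}
\end{theorem}

Without a sign condition on the energy, there is a gap in the possible rates.

\begin{theorem}\label{thm:dich}
There are $\alpha^*,c^*>0$ such that the following holds. Let $u_0\in H^{1/2}_{\rm e}$ satisfy $M(u_0)<M(Q)+\alpha^*$, and suppose that the solution blows up at a finite time $T$. Then either \eqref{eq:law} and \eqref{eq:conv} hold, or $E_0>0$ and
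\[
\|u(t)\|_{\dH}\ge\frac{c^*}{\sqrt{E_0}\,(T-t)}\quad\text{for $t$ close to $T$.}
\]
\end{theorem}

\begin{remark}[Method and novelties]
The bound \eqref{eq:KKP} rests on a profile, obtained by Borel summation, whose error is at most $e^{-c/b}$. For a lower bound on the rate one must show that the exponentially small radiation does not vanish, and for the constant one must find its exponent. We do both in Propositions~\ref{prop:Q} and~\ref{prop:Gamma}, which are the main new ingredients. Complex ordinary differential equations were used for the Benjamin--Ono soliton by Amick and Toland \cite{AT}. The principle that complex singularities govern effects beyond all orders is classical; see \cite{KS}.

From \cite{KKP} we take the tail computation at fixed order, the orthogonality conditions, the virial identity for $b_s$ and the corrected law for $\lambda$. We reprove these for our profile, which is constructed differently.
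\end{remark}

\begin{remark}[Comparison to NLS]
For the mass-critical Schr\"odinger equation, log-log solutions were constructed by Perelman \cite{Per}. Merle and Rapha\"el proved the upper bound in \cite{MR05,MR03}, convergence to the ground state in \cite{MR04}, and the exact law in \cite{MR06}. The analogue of Theorem~\ref{thm:dich} is due to Rapha\"el \cite{Ra} together with \cite{MR06}. Kwak and Kwon \cite{KK} recently proved the log-log lower bound for general radial solutions.

Our Lyapunov functional, which couples a refined virial estimate to the flux of mass, is modeled on that of \cite{MR06}, and so is the way it is integrated. For NLS, the radiation is computed from a second-order equation on the real axis. No such local equation is available for \eqref{eq:HW}.
\end{remark}

\subsection{Strategy of the proof}

Put $\Lambda=\frac12+y\partial_y$ and
\[
A_b\coloneqq|D|+1-ib\Lambda,\qquad N(f)\coloneqq|f|^2f .
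\]
For small $b>0$ we construct a smooth solution $W_b\approx Q$ of
\[
A_bW_b-N(W_b)=-\frac{i\sigma_b}{1+y^2},\qquad\sigma_b\in\R .
\]
It has a tail $d_b|y|^{-1/2-i/b}$. We must estimate $d_b$ from both sides.

On the real line, $|D|f=if'-\cC f$, where $\cC f$ is holomorphic in the upper half-plane. Treating $\cC f$ as a given source turns the equations for $Q$ and $W_b$ into complex ordinary differential equations. We show that $Q$ continues to the first quadrant and that its boundary values on the imaginary axis are not real above a branch point. This gives a nonzero jump across the axis, which persists for $W_b$. The jump solves a homogeneous linear equation, so we can follow it to infinity and compare it with the tail. The result is $b|d_b|^2\sim e^{-2\pi/b}$.

Removing the tail gives a profile $Q_b\in H^1$. We decompose $u$ around it at scale $\lambda$ and use the time $ds=dt/\lambda$. The virial identity for the remainder $\eps$ involves the form
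\[
\mathbf H(\eps)\coloneqq\tfrac12\|\eps\|_{\dH}^2+\int yQQ'\big(3(\Re\eps)^2+(\Im\eps)^2\big)\,dy .
\]
Write $(f,g)_r=\Re\int f\ol g$, $\|f\|_{\cH}^2=\|f\|_{\dH}^2+\|\jp y^{-2}f\|_{L^2}^2$, and
\[
\Pi(\eps)\coloneqq(\eps,Q)_r^2+(\eps,\Lambda Q)_r^2+(\eps,i\Lambda Q)_r^2+(\eps,i\Lambda^2Q)_r^2 .
\]
Like \cite{KKP}, we rely on the following result of Park, whose proof is computer-assisted. No other numerical input is used.

\begin{proposition}[{Spectral property, \cite[Theorem~1.2]{Park}}]\label{prop:Park}
There are $c,C>0$ such that $\mathbf H(\eps)\ge c\|\eps\|_{\cH}^2-C\,\Pi(\eps)$ for every $\eps\in H^{1/2}_{\rm e}$.
\end{proposition}

Up to powers of $b$, the virial identity gives $b_s\gtrsim-e^{-2\pi/b}$. The Lyapunov functional gives the opposite inequality for a small modification of $b$. Hence $b\log s\to2\pi$, and the law follows from $\lambda_s/\lambda\approx-b$.

\begin{remark}[Outside even symmetry]
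Proposition~\ref{prop:Park} covers only even functions, and we do not remove this restriction.
\end{remark}

\section{Notation and preliminaries}

\underline{\textit{Notation.}}
We write $a\lesssim a'$ or $a=O(a')$ if $|a|\le Ca'$, and $a\sim a'$ if $a\lesssim a'\lesssim a$. Constants do not depend on $b$ unless a subscript indicates it. We set $\jp y=(1+|y|^2)^{1/2}$, $a^\pm=\max(\pm a,0)$ and $\wh f(\xi)=\int fe^{-iy\xi}dy$, so that $\wh{\Lambda f}=-(\frac12+\xi\partial_\xi)\wh f$.

Fix a smooth even function $\chi$, nonincreasing in $|\xi|$, equal to $1$ on $[-1,1]$ and to $0$ outside $(-2,2)$. Put
\[
\theta(\xi)=-\xi\chi'(\xi),\qquad\varphi(y)=\frac1{1+y^2},\qquad\omega(y)=\frac y{1+y^2}.
\]
For these four functions a subscript denotes dilation, as in $\varphi_B=\varphi(\cdot/B)$. Let $S$ be the class of smooth even functions with $|f^{(j)}(y)|\lesssim_j\jp y^{-2-j}$ for all $j\ge0$. It is stable under products and under $\Lambda$.

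By \cite{KLR}, \eqref{eq:HW} has a unique maximal solution $u\in C([0,T);H^{1/2})$. It conserves $M$ and $E$, and $\|u(t)\|_{\dH}\to\infty$ as $t\uparrow T$ if $T<\infty$.

\medskip
\underline{\textit{Preliminary lemmas.}}

\begin{lemma}[Hardy inequality]\label{lem:Hardy}
For $B\ge2$ and $f\in H^{1/2}$, we have $\int\varphi_B|f|^2\lesssim B(\log B)^2\|f\|_{\cH}^2$. In particular, $\|\jp y^{-1}f\|_{L^2}\lesssim\|f\|_{\cH}$.
\end{lemma}

\begin{proof}
Let $f_k$ be the mean of $f$ on $I_k=[-2^k,2^k]$. The double integral formula for the $\dH$ norm gives $\int_{I_k}|f-f_k|^2\lesssim2^k\|f\|_{\dH}^2$. Hence $|f_{k+1}-f_k|\lesssim\|f\|_{\dH}$, and $\int_{I_k}|f|^2\lesssim2^k(1+k)^2\|f\|_{\cH}^2$ for $k\ge0$. Now sum over dyadic shells.
\end{proof}

\begin{lemma}\label{lem:symbol}
Let $|a|<1$, and suppose $|(\xi\partial_\xi)^jh(\xi)|\le\xi^a\jp\xi^{-2}$ for $\xi>0$ and $j\le2$. Then $\int_0^\infty h(\xi)e^{iz\xi}d\xi=O(\jp z^{-1-a})$ for $\Im z\ge0$.
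\end{lemma}

\begin{proof}
Since $h$ is integrable, we may assume $|z|\ge1$. Estimate the part $\chi(|z|\xi)h$ directly, and integrate the other part by parts twice.
\end{proof}

\underline{\textit{Linearized operator.}}
The derivative of $N$ is $N'(f)h=2|f|^2h+f^2\ol h$. Both $A_b$ and $N'(f)$ are symmetric for $(\cdot,\cdot)_r$. If $f,\Lambda f,\Lambda^2f\in H^1$, then
\begin{gather}
(A_bf-N(f),if)_r=0,\label{eq:id1}\\
(A_b-N'(f))\Lambda f=(\Lambda+1)(A_bf-N(f))-f+ib\Lambda f.\label{eq:id2}
\end{gather}
The second identity follows from $|D|\Lambda=(\Lambda+1)|D|$ and $N'(f)\Lambda f=(\Lambda+1)N(f)$.

The operator $L=A_0-N'(Q)$ acts as $L_+=A_0-3Q^2$ on real parts and as $L_-=A_0-Q^2$ on imaginary parts. We use the following facts from \cite{FL,KLR}. The function $Q$ is strictly decreasing on $(0,\infty)$, lies in every $H^k$, and satisfies $Q\lesssim\jp y^{-2}$ and $E(Q)=0$. The operators $L_\pm$ have essential spectrum $[1,\infty)$, and
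\[
\ker L_+=\R Q',\qquad\ker L_-=\R Q,\qquad L_-\ge0,\qquad L_+\Lambda Q=-Q .
\]
Since $Q$ minimizes $E$ on $\{M=M(Q)\}$, we also have $L_+\ge0$ on $Q^\perp$.

\begin{lemma}\label{lem:S}
We have $Q\in S$. If $f\in H^1$ is even and $L_\pm f\in S$, then $f\in S$.
\end{lemma}

\begin{proof}
In both cases $f=A_0^{-1}h$, where $h=cQ^2f+g$ and $g\in S$. We treat $f=Q$ first. All derivatives of $f$ are bounded. The kernel $\frac1\pi\int_0^\infty\frac{te^{-t}}{t^2+y^2}dt$ of $A_0^{-1}$ is integrable, and its $j$th derivative is $O(|y|^{-2-j})$ for $|y|\ge1$. Splitting $h$ with $\chi_{|y|/4}$ gives, for $|y|\ge2$,
\[
|f^{(j)}(y)|\lesssim|y|^{-2-j}\|h\|_{L^1}+\sum_{l\le j}|y|^{l-j}\sup_{|x|\ge|y|/4}|h^{(l)}(x)| .
\]
Suppose the desired bounds hold at orders below $j$. Then this inequality improves $|f^{(j)}|\lesssim\jp y^{-a}$ to $|f^{(j)}|\lesssim\jp y^{-\min(a+4,2+j)}$. Iterate from $a=0$.
\end{proof}

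\begin{lemma}[Localized coercivity]\label{lem:coer}
There are $c,C>0$ such that, for all large $B$ and all $\eps\in H^{1/2}_{\rm e}$,
\[
\mathbf Q_B(\eps)\coloneqq\|\eps\|_{\dH}^2+\int\varphi_B|\eps|^2-(N'(Q)\eps,\eps)_r\ge c\|\eps\|_{\cH}^2-C\,\Pi(\eps).
\]
\end{lemma}

\begin{proof}
Otherwise there are $B_n\to\infty$ and $\eps_n$ with $\|\eps_n\|_{\cH}=1$ and $\mathbf Q_{B_n}(\eps_n)+n\Pi(\eps_n)\le1/n$. Then $\Pi(\eps_n)\to0$ and $\int\varphi_{B_n}|\eps_n|^2$ is bounded. By Lemma~\ref{lem:Hardy} and Rellich's theorem, $\jp y^{-1}\eps_n\to\jp y^{-1}\eps$ in $L^2$ along a subsequence. Lower semicontinuity gives $\eps\in H^{1/2}_{\rm e}$, $\Pi(\eps)=0$ and $(L\eps,\eps)_r\le0$.

It follows that $L_+\Re\eps\in\R Q$ and $L_-\Im\eps=0$, so $\eps\in\R\Lambda Q+i\R Q$. Since $(Q,\Lambda^2Q)_r=-\|\Lambda Q\|_{L^2}^2$, the condition $\Pi(\eps)=0$ forces $\eps=0$. But then $\|\eps_n\|_{\cH}\to0$, a contradiction.
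\end{proof}

\section{Analytic continuation of the ground state}\label{sec:Q}

For $\Im z\ge0$, define
\[
\cC f(z)\coloneqq-\frac1\pi\int_0^\infty\xi\wh f(\xi)e^{iz\xi}\,d\xi .
\]
If $\xi\wh f\in L^1$, then $\cC f$ is holomorphic for $\Im z>0$ and continuous up to $\R$, and
\begin{equation}\label{eq:DC}
|D|f=if'-\cC f\quad\text{on }\R .
\end{equation}
For $f\in S$ and $\Im z>0$ we have
\begin{equation}\label{eq:Cdecay}
\cC f(z)=\frac1\pi\int\frac{f(t)\,dt}{(t-z)^2}=\frac1\pi\int\frac{f'(t)\,dt}{t-z},\qquad|\cC f(z)|\lesssim\jp z^{-2}.
\end{equation}
To see the bound, use the first formula for $\chi_{|z|/4}f$. The remaining part $f_1$ satisfies $|\cC f_1|\lesssim\|f_1'\|_{H^1}\lesssim|z|^{-5/2}$ when $|z|\ge1$.

Let $F_0=\cC Q$. By \eqref{eq:DC}, the function $q=Q$ solves
\begin{equation}\label{eq:ODEQ}
iq'=q^3-q+F_0(z)
\end{equation}
on $\R$. By \eqref{eq:Cdecay}, $\Im F_0$ is the Poisson extension of $Q'$, which is odd and nonpositive on $(0,\infty)$. Thus
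\begin{equation}\label{eq:F0}
F_0(-\ol z)=\ol{F_0(z)},\qquad\Im F_0(x+i\eta)<0\quad\text{for }x,\eta>0 .
\end{equation}

\begin{proposition}[Branch cut of $Q$]\label{prop:Q}
There is $\eta_0>0$ such that $Q$ extends continuously to $\{\Re z\ge0,\ \Im z\ge0\}\setminus\{i\eta_0\}$. The extension is holomorphic in the open quadrant, solves \eqref{eq:ODEQ}, and satisfies
\[
\Im Q(i\eta)\ne0\quad\text{for all }\eta>\eta_0 .
\]
\end{proposition}

\begin{proof}
\textbf{Step 1.} We continue $Q$ along vertical lines. For $x\in\R$, let $\eta\mapsto q(x+i\eta)$ be the maximal solution on $[0,h(x))$ of
\[
\partial_\eta q=q^3-q+F_0(x+i\eta),\qquad q(x)=Q(x).
\]
The set $\{0\le\eta<h(x)\}$ is relatively open in the closed half-plane, and $q$ is $C^1$ on it. The function $m=\partial_\eta q-i\partial_xq$ vanishes at $\eta=0$ and solves $\partial_\eta m=(3q^2-1)m$. Hence $m=0$ and $q$ is holomorphic. Also $q(-\ol z)=\ol{q(z)}$, and
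\begin{equation}\label{eq:Imq}
\partial_\eta\Im q=\big(3(\Re q)^2-(\Im q)^2-1\big)\Im q+\Im F_0 .
\end{equation}
By \eqref{eq:F0}, $\Im q<0$ whenever $x>0$ and $0<\eta<h(x)$.

\textbf{Step 2.} We describe the singularities. Suppose that a solution of \eqref{eq:ODEQ} on a vertical segment cannot be continued to the upper endpoint $z_0$. Then $p=1/q\to0$ there, and $(p,z)$ follows an integral curve of
\[
\frac{dz}{dp}=\frac{-ip}{1-p^2+p^3F_0(z)} .
\]
This equation is holomorphic near $(0,z_0)$. The value at $p=0$ of the solution through $(p,z)$ is a local first integral, and along our curve it must equal $z_0$. So the curve lies on the solution through $(0,z_0)$, which has the form $2i(z-z_0)=p^2+O(p^4)$. Inverting, we get for one choice of sign
\begin{equation}\label{eq:Puiseux}
q(z)=\frac1{\psi\big(\pm\sqrt{2i(z-z_0)}\big)},\qquad\psi(\tau)=\tau+O(\tau^2).
\end{equation}
Here $\psi$ is holomorphic near $0$ and the square root is the principal one.

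The right side of \eqref{eq:Puiseux} solves \eqref{eq:ODEQ} in a disc about $z_0$ slit along its upward radius. For the function $q$ of Step~1, the identity theorem and uniqueness along vertical lines show that \eqref{eq:Puiseux} also holds on the neighboring vertical lines, up to a height above $\Im z_0$. If $\Re z_0=0$, then $\psi$ has real coefficients, because $F_0(i\eta)$ is real.

\textbf{Step 3.} We claim that $h(x)=\infty$ for $x\ne0$. Otherwise \eqref{eq:Puiseux} holds near some $z_0$ with $\Re z_0>0$. For small real $t$, the argument of $\sqrt{2it}$ is $\frac\pi4\operatorname{sgn}t$. So $\Im q(z_0+t)$ takes both signs, which contradicts Step~1.

Next, $\eta_0\coloneqq h(0)$ is finite. Otherwise Schwarz reflection makes $q$ an even entire function. Then $q(z)=f(z^2)$, where $f=\sum f_nz^n$ has real coefficients and $\Im f<0$ in the upper half-plane. We have
\[
f_nr^n=\frac2\pi\int_0^\pi\Im f(re^{it})\sin nt\,dt,\qquad|\sin nt|\le n\sin t .
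\]
Hence $|f_n|r^n\le n|f_1|r$ for all $r>0$ and $n\ge1$, so $f$ is affine. This is impossible, since $Q$ is positive and tends to zero.

\textbf{Step 4.} Take $\eta_1$ slightly larger than $\eta_0$. By \eqref{eq:Puiseux}, $q(x+i\eta_1)$ has a nonreal limit as $x\downarrow0$. Solve \eqref{eq:ODEQ} up the imaginary axis from this value. There \eqref{eq:Imq} is homogeneous, so the solution is never real. It cannot blow up either: by Step~2, a solution that blows up at a point of the axis is real just below that point. Thus it is global. By continuous dependence on $x\ge0$, it is the boundary value of $q$.
\end{proof}

\section{Construction of blow-up profile}\label{sec:profile}

Large fixed powers of $b$ appear in this section. Their exact values have no significance.

\subsection{Tail computation}

The next lemma is the fixed-order part of \cite[Proposition~4.1]{KKP}, which builds on \cite{KLR}.

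\begin{lemma}\label{lem:P}
There are real $R_1,\dots,R_{50}\in S$ such that, for $P_b=Q+\sum_{j=1}^{50}(ib)^jR_j$, the error $\Psi_b^P=A_bP_b-N(P_b)$ is $b^{51}$ times a polynomial in $b$ with coefficients in $S$. Moreover,
\begin{equation}\label{eq:e1}
L_-R_1=\Lambda Q,\qquad e_1\coloneqq(R_1,\Lambda Q)_r>0,\qquad\partial_bM(P_b)=2e_1b+O(b^2).
\end{equation}
\end{lemma}

\begin{proof}
After $j-1$ steps, the error is a polynomial in $ib$ with real coefficients in $S$, and its lowest term is $(ib)^jG_j$. We remove this term by solving $L_+R_j=-G_j$ for even $j$ and $L_-R_j=-G_j$ for odd $j$. In the odd case, the coefficient of $b^j$ in \eqref{eq:id1} gives the solvability condition $(G_j,Q)_r=0$. Lemma~\ref{lem:S} gives $R_j\in S$. Since $G_1=-\Lambda Q$, we have $e_1=(L_-R_1,R_1)_r>0$.

Finally, $(A_b-N'(P_b))\partial_bP_b=i\Lambda P_b+O(b^{50})$. Pairing with $\Lambda P_b$ and using \eqref{eq:id2} gives $(\partial_bP_b,P_b)_r=b(\partial_bP_b,i\Lambda P_b)_r+O(b^{50})$.
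\end{proof}

\subsection{The outgoing self-similar profile}

Let $b>0$ be small. For integers $2\le k\le10$, let $X^k$ and $Y^k$ be the Banach spaces of even functions with integrable Fourier transform and finite norms
\[
\|f\|_{X^k}=\big\||\xi|^{3/5}\jp\xi^{k-3/5}\wh f\,\big\|_{L^\infty},\qquad\|f\|_{Y^k}=\big\|\jp\xi^k\wh f\,\big\|_{L^\infty}.
\]
Then $S\subset Y^k\subset X^k\cap H^1$, and
\begin{equation}\label{eq:tri}
\|f_1f_2f_3\|_{Y^k}\lesssim\|f_1\|_{X^k}\|f_2\|_{X^k}\|f_3\|_{X^k}.
\end{equation}
Indeed, $\wh f_j\in L^1\cap L^{3/2}$, and Young's inequality bounds the triple convolution in $L^\infty$. For $|\xi|\ge3$, one of the three frequencies has size at least $|\xi|/3$. We bound that factor pointwise and the other two in $L^1$.

Define
\[
\phi_b(\xi)\coloneqq|\xi|^{-1/2}e^{i(|\xi|+\log|\xi|)/b}.
\]
If $\wh f=h\phi_b$, then $\wh{A_bf}=ib\,\xi h'\phi_b$. Since $\phi_b$ decays slowly, $A_b$ is injective on $X^2$. Its inverse is given by
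\begin{equation}\label{eq:inv}
\wh{A_b^{-1}g}(\xi)=\frac ib\phi_b(\xi)\int_{|\xi|}^\infty\ol{\phi_b}\,\wh g\,d\xi',\qquad\|A_b^{-1}\|_{X^k\to X^k}\lesssim b^{-1},
\end{equation}
where the bound follows by taking absolute values.

\begin{lemma}\label{lem:W}
For small $b>0$, there are $w_b\in X^{10}$ and $\sigma_b=O(b^{50})$, with $\sigma_b$ real, such that $W_b=P_b+w_b$ solves
\begin{equation}\label{eq:W}
A_bW_b-N(W_b)=-i\sigma_b\varphi .
\end{equation}
Set $g_b=A_bw_b$. For $0\le j\le3$, the map $b\mapsto(\Lambda^jw_b,\Lambda^jg_b)$ is $C^1$ into $X^{8-j}\times Y^{8-j}$. Both this map and its derivative are $O(b^{45})$.
\end{lemma}

\begin{proof}
\textbf{Step 1.} We invert the linearized problem. On $\{h\in X^k:(h,iQ)_r=0\}\times\R$, define
\[
\mathcal M_b(h,\sigma)=h-A_b^{-1}\big(N'(P_b)h-i\sigma\varphi\big)\in X^k .
\]
With $h=f+h_1$, the equation $\mathcal M_0(h,\sigma)=f$ reads $Lh_1=N'(Q)f-i\sigma\varphi$. Exactly one $\sigma$ makes the right side orthogonal to $iQ$. Then $h_1\in H^1$ is determined up to a multiple of $iQ$, which is fixed by $(h,iQ)_r=0$. Since $A_0h_1\in L^1$, we have $|\wh h_1|\lesssim\jp\xi^{-1}\|f\|_{X^k}$. As $\wh{Q^2}$ decays rapidly, iteration gives $\|h_1\|_{Y^k}\lesssim\|f\|_{X^k}$. So $\mathcal M_0$ is invertible.

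Put $K=\Lambda A_0^{-1}$. From $A_bA_0^{-1}=I-ibK$ we get
\[
A_b^{-1}g=A_0^{-1}g+ibA_0^{-1}Kg-b^2A_b^{-1}K^2g
\]
whenever $g,Kg,K^2g\in X^k$. This applies to $g=\varphi$, because $\wh\varphi=\pi e^{-|\xi|}$. It also applies to $g=f_1f_2h$ with $f_1,f_2\in S$, and the three norms are then $O(\|h\|_{X^k})$. Indeed, $|\wh{K^jg}|\lesssim\sum_{l\le j}|\wh{y^lg}|$, and for $l\le2$ the Fourier transform of $y^lf_1f_2$ is bounded and rapidly decreasing. By \eqref{eq:inv}, $\mathcal M_b=\mathcal M_0+O(b)$ in operator norm. Thus $\mathcal M_b^{-1}$ is uniformly bounded for each $k$.

\textbf{Step 2.} Equation \eqref{eq:W} is $A_bw=\mathcal G(b,w,\sigma)$, where
\[
\mathcal G(b,w,\sigma)=N(P_b+w)-N(P_b)-\Psi_b^P-i\sigma\varphi .
\]
By \eqref{eq:tri}, $\mathcal G$ is a continuous polynomial map from $\R\times X^k\times\R$ to $Y^k$. We rewrite the equation as
\[
(w,\sigma)=\mathcal M_b^{-1}A_b^{-1}\big[N(P_b+w)-N(P_b)-N'(P_b)w-\Psi^P_b\big].
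\]
The right side is $O(b^{-1}\|w\|_{X^{10}}^2+b^{50})$, and it is a contraction on a ball of radius $Cb^{50}$ in $X^{10}\times\R$. This gives $(w_b,\sigma_b)$, with $\|g_b\|_{Y^{10}}\lesssim b^{50}$. The identity
\begin{equation}\label{eq:Lw}
ib\Lambda w_b=A_0w_b-g_b
\end{equation}
then gives $\|\Lambda w_b\|_{X^9}\lesssim b^{49}$.

\textbf{Step 3.} For $b'$ near $b$,
\[
A_b(w_{b'}-w_b)=g_{b'}-g_b+i(b'-b)\Lambda w_{b'} .
\]
Apply $A_b^{-1}$ and the mean value formula for $\mathcal G$, noting that $\partial_b\mathcal G=O(b^{50})$. This gives a linear equation for the difference quotient of $(w,\sigma)$. Its operator is $\mathcal M_b+O(b^{49}+|b'-b|/b)$, and its source is $O(b^{48})$ in $X^9$. Hence $(w_b,\sigma_b)$ is locally Lipschitz in $X^9\times\R$, with constant $O(b^{48})$.

By \eqref{eq:Lw}, $\Lambda w_b$ is locally Lipschitz in $X^8$, so the quotients converge in $X^8\times\R$. The derivative is bounded in $X^9\times\R$ and solves the differentiated equation. The same differencing argument shows that it is continuous in $X^8\times\R$. This proves the case $j=0$, with bounds $b^{50}$ for the map and $b^{48}$ for its derivative. The other cases follow inductively from \eqref{eq:Lw}, \eqref{eq:tri} and the Leibniz rule for $y\partial_y$. Each step costs one derivative and one power of $b$.
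\end{proof}

Lemma~\ref{lem:symbol}, with $a=-3/5$ and $a=2/5$, gives
\begin{equation}\label{eq:wdecay}
|w_b(y)|\lesssim b^{45}\jp y^{-2/5},\qquad|\cC w_b(z)|+|\cC\ol{w_b}(z)|\lesssim b^{45}\jp z^{-7/5}.
\end{equation}
We define the \emph{radiation coefficient} $a_b$ and its squared modulus by
\[
a_b\coloneqq\frac ib\int_0^\infty\ol{\phi_b}\,\wh g_b\,d\xi,\qquad\Gamma_b\coloneqq|a_b|^2 .
\]
By Lemma~\ref{lem:W}, $a_b$ is $C^1$ in $b$, and
\begin{equation}\label{eq:acrude}
|a_b|+|\partial_ba_b|\lesssim b^{42}.
\end{equation}
By \eqref{eq:inv},
\begin{equation}\label{eq:low}
\wh w_b(\xi)-a_b\phi_b(\xi)=-\frac ib\int_0^1t^{-\frac12-\frac ib}e^{i(1-t)|\xi|/b}\,\wh g_b(t\xi)\,dt .
\end{equation}
In particular, $\wh W_b-a_b\phi_b$ is bounded.

\subsection{Size of the radiation}

\begin{proposition}\label{prop:Gamma}
For small $b>0$, we have $\Gamma_b\sim b^{-1}e^{-2\pi/b}$.
\end{proposition}

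\begin{proof}
Put $F_1=\cC W_b-i\sigma_b\varphi$ and $F_2=\cC\ol{W_b}+i\sigma_b\varphi$. By \eqref{eq:DC} and \eqref{eq:W}, the pair $(U,V)=(W_b,\ol{W_b})$ solves on $\R$ the system
\begin{equation}\label{eq:UV}
\begin{aligned}
i(1-bz)U'+(1-\tfrac{ib}2)U&=H_1\coloneqq U^2V+F_1,\\
i(1+bz)V'+(1+\tfrac{ib}2)V&=H_2\coloneqq V^2U+F_2 .
\end{aligned}
\end{equation}

\textbf{Step 1.} We continue $(U,V)$ to the convex set
\[
\Omega=\{x+i\eta:\ x,\eta\ge0,\ x+\eta\ge r_0\}.
\]
Here $r_0>\max(2,\eta_0)$ is a large constant and $b<1/r_0$. For $z\in\Omega$, write $r=b|z|$ and
\[
m(z)=b(r^{-1}+r^{-2/5}),\qquad m_1(z)=b^2(r^{-2}+r^{-2/5}).
\]
By \eqref{eq:Cdecay} and \eqref{eq:wdecay}, with constants independent of $r_0$ and $b$,
\begin{equation}\label{eq:m}
|F_1|+|F_2|\lesssim m_1,\qquad m^3\lesssim r_0^{-4/5}m_1,\qquad|W_b|\lesssim m\ \text{ on }[r_0,\infty).
\end{equation}

We integrate \eqref{eq:UV} along the segments $z_t=(1-t)/b+tz$, which start at the singular point $1/b$. With $\varpi(z)=(1+bz)^{1/2-i/b}$, this leads to
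\begin{equation}\label{eq:Volterra}
\begin{aligned}
U(z)&=\frac ib\int_0^1t^{-\frac12+\frac ib}H_1(z_t)\,dt,\\
V(z)&=\frac{\varpi(1/b)}{\varpi(z)}\ol{W_b(1/b)}-i\int_0^1\frac{\varpi(z_t)}{\varpi(z)}\,\frac{z-1/b}{1+bz_t}\,H_2(z_t)\,dt .
\end{aligned}
\end{equation}
The pair $(W_b,\ol{W_b})$ solves \eqref{eq:Volterra} on $[r_0,\infty)$, because it is $C^1$ across $1/b$.

We have $|\varpi(z)|=|1+bz|^{1/2}e^{\arg(1+bz)/b}$. For $z\in\Omega$,
\[
0\le\arg(1+bz_t)\le\arg(1+bz),\quad|1+bz_t|\ge t|1+bz|,\quad|bz-1|\le|1+bz| .
\]
Hence both kernels in \eqref{eq:Volterra} are at most $b^{-1}t^{-1/2}$ in modulus. The term containing $W_b(1/b)=O(b^2)$ is $O(m)$. Moreover,
\begin{equation}\label{eq:key}
\frac1b\int_0^1t^{-1/2}m_1(z_t)\,dt\lesssim m(z).
\end{equation}
To check this, note that $b|z_t|\sim r_t\coloneqq1-t+tr$. Since $r_t\ge tr$, we have $\int_0^1t^{-1/2}r_t^{-2/5}dt\lesssim r^{-2/5}$. If $r\le1$, then $\int_0^1t^{-1/2}r_t^{-2}dt\lesssim r^{-1}$. If $r\ge1$, then $r_t^{-2}\le r_t^{-2/5}$.

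By \eqref{eq:m} and \eqref{eq:key}, we can fix a large $C_0$, and then a large $r_0$, so that \eqref{eq:Volterra} defines a contraction on the set of pairs that are continuous on $\Omega$, holomorphic inside, and satisfy
\begin{equation}\label{eq:UVbound}
|U|+|V|\le C_0m .
\end{equation}
The same contraction estimate on $[r_0,\infty)$ shows that the fixed point equals $(W_b,\ol{W_b})$ there. It solves \eqref{eq:UV} in the interior and, by continuity, along the boundary.

\textbf{Step 2.} We estimate the jump
\[
J(\eta)\coloneqq U(i\eta)-\ol{V(i\eta)},\qquad\eta\ge r_0 .
\]
As $b\to0$, both $F_1$ and $F_2$ converge uniformly to $F_0$ on the segment from $r_0$ to $ir_0$, and $W_b(r_0)\to Q(r_0)$. By Proposition~\ref{prop:Q}, the pair $(Q,Q)$ solves the limiting system along this segment. Continuous dependence gives
\begin{equation}\label{eq:J0}
J(r_0)\to2i\Im Q(ir_0)\ne0 .
\end{equation}

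Since $W_b$ is even, the Fourier transform of $\ol{W_b}$ is the conjugate of $\wh W_b$. Hence $F_2(i\eta)=\ol{F_1(i\eta)}$. The sources therefore cancel when we subtract the conjugate of the second equation in \eqref{eq:UV} from the first:
\[
(1-ib\eta)\partial_\eta J+(1-\tfrac{ib}2)J=(U+\ol V)VJ-\ol V^2\,\ol J .
\]
So $J$ never vanishes, and \eqref{eq:UVbound} gives
\[
\partial_\eta\log|J|=-\frac{1+b^2\eta/2}{1+b^2\eta^2}+O\Big(\frac{\eta^{-2}+b^{6/5}\eta^{-4/5}}{1+b\eta}\Big).
\]
The error is integrable on $[r_0,\infty)$, uniformly in $b$. With \eqref{eq:J0}, we obtain
\begin{equation}\label{eq:J}
|J(\eta)|\sim(1+b^2\eta^2)^{-1/4}e^{-\arctan(b\eta)/b}\quad\text{for all }\eta\ge r_0 .
\end{equation}

\textbf{Step 3.} We now fix $b$ and let $|z|\to\infty$ in $\Omega$. By \eqref{eq:wdecay} and \eqref{eq:UVbound}, $H_1$ and $H_2$ are $O_b(|z|^{-6/5})$. By \eqref{eq:UV}, the derivatives of $(z-1/b)^{1/2+i/b}U$ and $(z+1/b)^{1/2-i/b}V$ are $O_b(|z|^{-17/10})$. Integrate along the real axis, where $V=\ol U$, and then along circular arcs. We find $d_b\in\mathbb C$ such that, uniformly in $\arg z$,
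\[
z^{\frac12+\frac ib}U(z)\to d_b,\qquad z^{\frac12-\frac ib}V(z)\to\ol{d_b}.
\]
On the imaginary axis, this gives
\[
\eta^{1/2}|U(i\eta)|\to|d_b|e^{\pi/(2b)},\qquad\eta^{1/2}|V(i\eta)|\to|d_b|e^{-\pi/(2b)}.
\]
By \eqref{eq:J}, $\eta^{1/2}|J(\eta)|\sim b^{-1/2}e^{-\pi/(2b)}$ for large $\eta$. Therefore
\[
|d_b|\sim b^{-1/2}e^{-\pi/b}.
\]

It remains to compare $d_b$ with $a_b$. As $\tau\to\infty$, the function $\tau^{1/2+i/b}W_b(\tau y)$ tends to $d_b|y|^{-1/2-i/b}$ as a tempered distribution. Since $\wh W_b-a_b\phi_b$ is bounded, its Fourier transform tends to $a_b|\xi|^{-1/2+i/b}$. Test against a Gaussian. The two integrals $\int|y|^{-1/2\pm i/b}e^{-y^2/2}dy$ are conjugate, and they are nonzero because Euler's gamma function has no zeros. Hence $|a_b|=\sqrt{2\pi}\,|d_b|$.
\end{proof}

\subsection{Construction of the almost self-similar profile}

We remove the radiation below the frequency $\nu=b^{30}$. For small $b>0$, define
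\[
\wh\zeta_b=a_b\chi_\nu\phi_b,\qquad Q_b=W_b-\zeta_b .
\]
By \eqref{eq:W}, the error $\Psi_b\coloneqq A_bQ_b-N(Q_b)$ equals $\Psi_b^0+\Psi_b^1$, where $\Psi^0_b=-A_b\zeta_b$ and
\begin{equation}\label{eq:Psi}
\wh{\Psi_b^0}=iba_b\theta_\nu\phi_b,\qquad\Psi_b^1=N(W_b)-N(Q_b)-i\sigma_b\varphi .
\end{equation}
For negative parameters, set $Q_{-b}=\ol{Q_b}$, $\Psi^j_{-b}=\ol{\Psi^j_b}$ and $\Gamma_{-b}=\Gamma_b$. At $b=0$, set $Q_0=Q$ and $\Psi_0^j=0$, and interpret any power of $b$ times $\Gamma_b$ or $\Gamma_b^{1/2}$ as zero.

\begin{proposition}\label{prop:Qb}
For small $|b|$, the following hold.
\begin{enumerate}
\item For $0\le j\le3$, the map $b\mapsto\Lambda^j(Q_b-P_b)$ is $C^1$ into $Y^2$. Both this map and its derivative are $O(b^{10})$.
\item We have
\begin{gather*}
\|\Psi_b\|_{L^2}\lesssim|b|\Gamma_b^{1/2},\qquad\|\Lambda\Psi_b^0\|_{\dot H^{-1/2}}\lesssim|b|^{-15}\Gamma_b^{1/2},\\
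\|\Psi_b^1\|_{Y^2}+\|\Lambda\Psi_b^1\|_{Y^2}\lesssim b^2\Gamma_b^{1/2}.
\end{gather*}
\item We have $|Q_b(y)|\lesssim\jp y^{-1}$. For $b>0$ and $|\xi|\le\nu$, we have $|\wh Q_b(\xi)-\wh Q_b(0)|\lesssim b^{-2}|\xi|^{1/5}$.
\end{enumerate}
\end{proposition}

\begin{proof}
It suffices to treat $b>0$, since the bounds in (1) give regularity across $b=0$.

(1) Let $f=w_b-\zeta_b=Q_b-P_b$. By Lemma~\ref{lem:W} and \eqref{eq:acrude}, $f$ and $\partial_bf$ are $O(b^{40})$ in $X^8$. On $|\xi|\ge\nu/2$, passing to $Y^8$ costs a factor $\nu^{-3/5}=b^{-18}$. On $|\xi|<\nu$, the function $\wh f$ is given by \eqref{eq:low}, so it and its $b$-derivative are $O(b^{42})$. Thus $f$ is $C^1$ into $Y^8$, with both bounds $O(b^{22})$.

By \eqref{eq:Psi} and \eqref{eq:acrude}, the same is true of $\Lambda^j\Psi_b^0$ for $j\le2$. We now use $ib\Lambda f=A_0f-g_b-\Psi_b^0$ three times. Each use costs one derivative and at most a factor $b^{-2}$.

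(2) The bounds for $\Psi_b^0$ follow from \eqref{eq:Psi} and Plancherel's theorem. Since $\nu^{1/10}=b^3$, the functions $\zeta_b$, $\Lambda\zeta_b$ and $\Psi_b^0$ are $O(b^2|a_b|)$ in $X^2$. By \eqref{eq:tri}, the difference $N(W_b)-N(Q_b)$ and its image under $\Lambda$ are $O(b^2|a_b|)$ in $Y^2$. Finally, \eqref{eq:id1} gives
\[
\sigma_b(\varphi,Q_b)_r=(\Psi_b^0+N(W_b)-N(Q_b),iQ_b)_r=O(b^2|a_b|),
\]
and $(\varphi,Q_b)_r\sim1$.

(3) The first bound follows from (1) and Lemma~\ref{lem:symbol} with $a=0$. By \eqref{eq:wdecay} and the formula for $\mathcal G$, we have $|g_b|+|P_b|\lesssim\jp y^{-6/5}$. Hence $\wh g_b$ and $\wh P_b$ are uniformly H\"older continuous with exponent $1/5$. The second bound now follows from \eqref{eq:low}.
\end{proof}

\section{Modulation analysis}

Throughout this section, $u$ is even, $M(u_0)<M(Q)+\alpha^*$, and either $E_0<0$ or $T<\infty$. The letter $\delta$ denotes positive constants that can be made arbitrarily small by decreasing $\alpha^*$.

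\begin{lemma}[Decomposition]\label{lem:dec}
There are $t_0<T$ and $C^1$ functions $\lambda>0$, $\gamma$, $b$ on $[t_0,T)$ such that
\[
v(t,y)\coloneqq e^{-i\gamma}\lambda^{1/2}u(t,\lambda y)=Q_b(y)+\eps(t,y),\qquad\|\eps\|_{H^{1/2}}+|b|\le\delta,
\]
and
\begin{equation}\label{eq:orth}
(\eps,\Lambda Q_b)_r=(\eps,i\Lambda Q_b)_r=(\eps,i\Lambda^2Q_b)_r=0 .
\end{equation}
\end{lemma}

The proof is in Appendix~\ref{app}. Note that $\lambda|E_0|=|E(v)|\le\delta$. Put
\[
s=\int_{t_0}^t\frac{dt'}{\lambda},\qquad\ell=\frac{\lambda_s}\lambda+b,\qquad\tilde\gamma_s=\gamma_s-1,\qquad L_b=A_b-N'(Q_b).
\]
With $\mathcal N(\eps)=N(Q_b+\eps)-N(Q_b)-N'(Q_b)\eps$, equation \eqref{eq:HW} becomes
\begin{equation}\label{eq:eps}
i\eps_s=L_b\eps-\mathcal N(\eps)+\Psi_b-ib_s\partial_bQ_b+(\tilde\gamma_s+i\ell\Lambda)(Q_b+\eps).
\end{equation}
We only test this equation against functions $f$ with $f,\Lambda f\in H^1$.

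We measure the remainder by
\[
\cE\coloneqq\|\eps\|_{\cH}^2+b^2\Gamma_b .
\]
If $f=f_0+f_1$, with $|f_0|\le K\jp y^{-2}$ and $\|f_1\|_{Y^2}\le K|b|^{1/2}$, then
\begin{equation}\label{eq:loc}
|(\eps,f)_r|+\|f\eps\|_{L^2}\lesssim K\cE^{1/2}.
\end{equation}
For $f_0$ this is Lemma~\ref{lem:Hardy}. For $f_1$, the frequencies $|\xi|\ge1$ of $\eps$ are $O(\cE^{1/2})$ in $L^2$. Splitting the remaining frequencies at $|\xi|=b^2\Gamma_b$, and using Proposition~\ref{prop:Gamma}, gives $\int_{|\xi|\le1}|\wh\eps|\lesssim|b|^{-1/2}\cE^{1/2}$. This proves \eqref{eq:loc}.

By Proposition~\ref{prop:Qb}, for $j\le3$ the bound \eqref{eq:loc} applies to $\Lambda^jQ_b$ and $\Lambda^j\partial_bQ_b$ with $K\sim1$, and to $\Lambda^j(Q_b-Q)$ with $K\sim|b|$. It also gives $(\eps,\Lambda\Psi^1_b)_r=O(\delta\cE)$. Terms of higher order in $\eps$ are controlled by \eqref{eq:loc} and
\[
\|\eps\|_{L^4}^2\lesssim\|\eps\|_{L^2}\|\eps\|_{\dH}\le\delta\cE^{1/2}.
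\]

\subsection{Modulation and virial estimates}

Set
\[
\kappa_0(b)=(\partial_bQ_b,i\Lambda Q_b)_r=e_1+O(|b|),\qquad\kappa=\kappa_0(b)-(\eps,i\Lambda\partial_bQ_b)_r .
\]

\begin{lemma}\label{lem:mod}
The time $s$ ranges over $[0,\infty)$, and
\begin{gather}
|\ell|+|\tilde\gamma_s|+|b_s|\lesssim\cE^{1/2},\label{eq:mod}\\
\kappa b_s+(\eps,\Lambda\Psi_b^0)_r\ge c\cE-\lambda E_0-\tfrac12\lambda|E_0|-Cb^2\Gamma_b,\label{eq:V0}\\
b_s\ge c(\cE+\lambda E_0^-)-C(\lambda E_0^++b^{-30}\Gamma_b),\label{eq:V}\\
|b_s|\lesssim\cE+\lambda|E_0|+b^{-30}\Gamma_b.\label{eq:bs}
\end{gather}
Moreover, there are $C^1$ functions $\lambda_\pm\in[\lambda/2,2\lambda]$ such that
\begin{equation}\label{eq:lpm}
\pm(\partial_s\log\lambda_\pm+b)\le C(b^2+\lambda E_0^+).
\end{equation}
\end{lemma}

\begin{proof}
Differentiate \eqref{eq:orth} and use \eqref{eq:eps} and \eqref{eq:loc}. This gives a linear system for $(\ell,b_s,\tilde\gamma_s)$ with right side $O(\cE^{1/2})$. Its matrix is within $O(\delta)$ of
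\begin{equation}\label{eq:matrix}
\begin{pmatrix}
\|\Lambda Q\|_{L^2}^2&0&0\\
0&-e_1&0\\
0&-(R_1,\Lambda^2Q)_r&\|\Lambda Q\|_{L^2}^2
\end{pmatrix},
\end{equation}
which proves \eqref{eq:mod}. In particular, $|\lambda_s/\lambda|\le1$. If $s$ were bounded, then $\lambda$ would be bounded above and below. Thus $T$ would be finite and $\|u\|_{\dH}$ bounded, which is impossible.

We have $E'(Q_b)=\Psi_b-Q_b+ib\Lambda Q_b$. By scaling, $E(Q_b)=(E'(Q_b),\Lambda Q_b)_r=(\Psi_b,\Lambda Q_b)_r$. Conservation of energy therefore reads
\begin{equation}\label{eq:energy}
\lambda E_0=(\Psi_b,\Lambda Q_b)_r+(E'(Q_b),\eps)_r+E_2,
\end{equation}
where
\[
E_2=\tfrac12\|\eps\|_{\dH}^2-\tfrac12(N'(Q)\eps,\eps)_r+O(\delta\cE).
\]
Using \eqref{eq:orth}, we deduce
\begin{equation}\label{eq:epsQ}
(\eps,Q_b)_r=E_2-\lambda E_0+O(|b|\Gamma_b^{1/2}),\qquad\Pi(\eps)\lesssim\delta(\cE+\lambda|E_0|)+b^2\Gamma_b .
\end{equation}

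Now differentiate $(\eps,i\Lambda Q_b)_r=0$. The terms containing $\ell$ and $\tilde\gamma_s$ vanish by \eqref{eq:orth}, so
\[
\kappa b_s=-(\eps,L_b\Lambda Q_b)_r+(\mathcal N(\eps),\Lambda Q_b)_r-(\Psi_b,\Lambda Q_b)_r .
\]
By \eqref{eq:id2}, $L_b\Lambda Q_b=\Lambda\Psi_b+E'(Q_b)$. Inserting \eqref{eq:energy}, we obtain
\[
\kappa b_s+(\eps,\Lambda\Psi_b)_r=-\lambda E_0+E_2+(\mathcal N(\eps),\Lambda Q_b)_r=-\lambda E_0+\mathbf H(\eps)+O(\delta\cE).
\]
Proposition~\ref{prop:Park} and \eqref{eq:epsQ} give \eqref{eq:V0}. Since $|(\eps,\Lambda\Psi_b^0)_r|\lesssim|b|^{-15}\Gamma_b^{1/2}\cE^{1/2}$ and $\kappa\sim1$, we also get \eqref{eq:V} and \eqref{eq:bs}.

Finally, test \eqref{eq:eps} against $iR_1$. By $L(iR_1)=i\Lambda Q$ and \eqref{eq:orth}, we have $(\eps,L_b(iR_1))_r=O(|b|\cE^{1/2})$. Both $(\partial_bQ_b,R_1)_r$ and $(Q_b,iR_1)_r$ are $O(|b|)$. Hence
\[
\partial_s(\eps,R_1)_r=e_1\ell+O(\cE+b^2).
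\]
Set $\tilde\lambda=\lambda\exp(-(\eps,R_1)_r/e_1)$. By \eqref{eq:V}, there is $C_1>0$ such that
\[
|\partial_s\log\tilde\lambda+b|\le C_1b_s+C(b^2+\lambda E_0^+).
\]
Take $\lambda_\pm=\tilde\lambda e^{\mp C_1b}$.
\end{proof}

As in \cite{Ra}, we separate the two regimes by comparing $b^2$ with $\lambda E_0$.

\begin{lemma}\label{lem:regime}
We have $T<\infty$, and one of the following holds.
\begin{enumerate}
\item[(a)] For all large $s$, we have $b>0$, $\lambda\le e^{-\sqrt s}$ and $\lambda|E_0|\le b^2\Gamma_b$.
\item[(b)] $E_0>0$ and $\lambda\lesssim E_0(T-t)^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $K$ be a large constant. Suppose first that $b>(K\lambda_+E_0^+)^{1/2}$ at some time. As long as this holds, \eqref{eq:V} and \eqref{eq:lpm} give
\[
b_s\ge-b^2/100,\qquad\partial_s\log\lambda_+\le-b/2 .
\]
So $b$ stays positive and $b^2/\lambda_+$ increases, and the condition persists.

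For large $s$ we get $b\ge50/s$ and $\lambda\le s^{-24}$, hence $\lambda|E_0|\le b^{10}$. Then \eqref{eq:V} gives $b_s\ge-Cb^{10}$, so $b\gtrsim s^{-1/9}$. Consequently $\lambda\le e^{-\sqrt s}\le e^{-1/b^2}$ for large $s$. This proves (a), and $T=t_0+\int_0^\infty\lambda\,ds$ is finite.

Otherwise, $b\le(K\lambda_+E_0^+)^{1/2}$ at all times, and \eqref{eq:lpm} gives
\begin{equation}\label{eq:case2}
\partial_s\log\lambda_-\ge\tfrac12b^--C(\lambda E_0^+)^{1/2}.
\end{equation}
If $E_0>0$, then $T<\infty$ by assumption, and $\lambda\to0$. Integrating $\partial_t\sqrt{\lambda_-}\ge-C\sqrt{E_0}$ from $t$ to $T$ gives (b).

If $E_0\le0$, then $b\le0$ and $\lambda$ is bounded below by \eqref{eq:case2}. So $T=\infty$, and therefore $E_0<0$. Since $\lambda|E_0|\le\delta$, \eqref{eq:case2} also gives $\int_0^\infty|b|\,ds<\infty$. But $b_s\ge c\lambda|E_0|-|b|$ by \eqref{eq:V}, so $b\to\infty$. This is a contradiction.
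\end{proof}

\subsection{Refined virial estimate and mass flux}

From now on we assume (a) and consider only large $s$. Put
\[
B=e^{5/b},\qquad\cD=\|\omega_Bv\|_{L^2}.
\]
Thus $\cD^2$ measures the mass near $|y|=B$. The next lemma replaces the negative term in \eqref{eq:V} by a positive one, at the cost of $\cD^2$. It plays the role of the refined virial estimate of \cite{MR06}.

\begin{lemma}\label{lem:refined}
There is a $C^1$ family $Z_b\in H^1$, defined for small $b>0$, such that $\|Z_b\|_{L^2}\lesssim b^{-2}\Gamma_b^{1/2}$ and
\begin{equation}\label{eq:refined}
\kappa_0(b)b_s-\partial_s(\eps,iZ_b)_r\ge c(\cE+\Gamma_b)-C\cD^2 .
\end{equation}
\end{lemma}

\begin{proof}
\textbf{Step 1.} We construct $Z_b$ so as to move the source $\Lambda\Psi_b^0$ out to $|y|\sim B$. For $0<\mu<1$, define $G_\mu$ by $\wh G_\mu=\theta_\mu\phi_b$, so that $\Psi_b^0=iba_bG_\nu$. We have
\begin{equation}\label{eq:LG}
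\wh{\Lambda G_\mu}=-\Big(\frac ib(1+|\xi|)\theta_\mu+\xi\partial_\xi\theta_\mu\Big)\phi_b .
\end{equation}
Let $\mathfrak m(f)=\int_0^\infty\ol{\phi_b}\wh f\,d\xi$. Then $\mathfrak m(G_\mu)=1$ and $\mathfrak m(\Lambda G_\mu)=-\frac ib(1+O(\mu))$. Take $\mu=1/(bB)$, and define
\[
\Phi_b=-\frac{\mathfrak m(\Lambda\Psi_b^0)}{\mathfrak m(yG_\mu')}\,yG_\mu',\qquad Z_b=A_b^{-1}(\Lambda\Psi_b^0+\Phi_b).
\]
The coefficient of $yG_\mu'$ in $\Phi_b$ is $O(b|a_b|)$.

Since $\mathfrak m(\Lambda\Psi_b^0+\Phi_b)=0$, formulas \eqref{eq:inv} and \eqref{eq:LG} give $\wh Z_b=a_bh\phi_b$. Here $h$ is smooth in $(b,\xi)$, is supported in $\mu\le|\xi|\le2\nu$, and satisfies
\[
|h|+|\xi\partial_\xi h|\lesssim b^{-1},\qquad|\partial_bh|\lesssim b^{-3},\qquad h=\tfrac ib(\chi_\nu+O(b))\ \text{ for }|\xi|\ge\nu .
\]
We have $|\log\mu|\lesssim1/b$. Using Proposition~\ref{prop:Gamma}, \eqref{eq:acrude} and $\pi>5/2$, we obtain the stated $L^2$ bound, together with
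\begin{equation}\label{eq:Z}
\begin{gathered}
\|\wh Z_b\|_{L^1}\lesssim b^{14}|a_b|,\qquad\|\partial_bZ_b\|_{L^2}\lesssim b^{-5}(|a_b|+|\partial_ba_b|)\lesssim b^{37},\\
\|Z_b\|_{\dot H^{-1/2}}+\|\Lambda Z_b\|_{\dot H^{-1/2}}\lesssim b^{-2}\mu^{-1/2}|a_b|\le b .
\end{gathered}
\end{equation}
Since $\int_0^\infty\theta\chi\,d\xi/\xi=\frac12$, we also have
\begin{equation}\label{eq:gain}
(\Psi_b^0,Z_b)_r=\frac{\Gamma_b}{2\pi}(1+O(b)).
\end{equation}

\textbf{Step 2.} We estimate $(\eps,\Phi_b)_r$. By Plancherel's theorem,
\[
\|\Phi_b/y\|_{L^2}\lesssim b\mu|a_b|=|a_b|/B,\qquad\|y\Phi_b\|_{L^2}\lesssim\frac{|a_b|}{b\mu}=B|a_b| .
\]
As $1/\omega_B=B/y+y/B$, it follows that $|(v,\Phi_b)_r|\lesssim\cD|a_b|$.

Next, $\int\wh\Phi_b=2\pi\Phi_b(0)=0$, and $\wh\Phi_b$ is supported in $|\xi|\le2\mu$ with $\|\wh\Phi_b\|_{L^1}\lesssim\mu^{1/2}|a_b|$. Proposition~\ref{prop:Qb}(3), Proposition~\ref{prop:Gamma} and $7/2>\pi$ give
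\[
|(Q_b,\Phi_b)_r|\lesssim b^{-2}\mu^{7/10}|a_b|\le b\Gamma_b .
\]
Hence
\begin{equation}\label{eq:Phi}
|(\eps,\Phi_b)_r|\lesssim\cD\,\Gamma_b^{1/2}+b\Gamma_b .
\end{equation}

\textbf{Step 3.} We have $\partial_s(\eps,iZ_b)_r=-(i\eps_s,Z_b)_r+b_s(\eps,i\partial_bZ_b)_r$. Write \eqref{eq:eps} as
\[
i\eps_s=A_b\eps+\Psi_b^0+(\tilde\gamma_s+i\ell\Lambda)\eps+f .
\]
Then $\|\wh f\|_{L^\infty}\lesssim\cE^{1/2}$. This follows from \eqref{eq:mod}, Proposition~\ref{prop:Qb} and
\[
\|N(Q_b+\eps)-N(Q_b)\|_{L^1}\lesssim\|Q_b\eps\|_{L^2}+\|\eps\|_{L^2}\|\eps\|_{L^4}^2\lesssim\cE^{1/2}.
\]
By (a) and \eqref{eq:bs}, $|b_s|\lesssim\cE+b^{-30}\Gamma_b$. So \eqref{eq:Z} gives
\[
-\partial_s(\eps,iZ_b)_r=(\eps,\Lambda\Psi_b^0+\Phi_b)_r+(\Psi_b^0,Z_b)_r+O\big(b(\cE+\Gamma_b)\big).
\]
Also $|(\kappa-\kappa_0)b_s|\lesssim\cE^{1/2}(\cE+b^{-30}\Gamma_b)\le\delta\cE$. Combining these estimates with \eqref{eq:V0}, \eqref{eq:gain} and \eqref{eq:Phi} proves \eqref{eq:refined}.
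\end{proof}

The term $\cD^2$ is controlled by the loss of local mass.

\begin{lemma}[Mass flux]\label{lem:flux}
Let $M_B=\int\varphi_B|v|^2$. Whenever $\cE\le b^8$, we have
\[
\partial_sM_B\le-b\cD^2+Cb^{-1}B^{-2}.
\]
\end{lemma}

\begin{proof}
Write $M_B=\int\varphi(x/(\lambda B))|u|^2dx$. Since $y\varphi'=-2\omega^2$,
\[
\partial_sM_B=2\Big(\frac{\lambda_s}\lambda+\frac{B_s}B\Big)\cD^2-2(i|D|v,\varphi_Bv)_r .
\]
By \eqref{eq:mod}, the expression in parentheses is $-b+O(b^2)$. The commutator $[|D|,\varphi_B]$ has kernel
\[
\frac{\varphi_B(x)-\varphi_B(y)}{\pi(x-y)^2}=-\frac{\omega_B(x)\varphi_B(y)+\varphi_B(x)\omega_B(y)}{\pi B(x-y)} .
\]
The Hilbert transform is bounded on $L^2$, so $|(i|D|v,\varphi_Bv)_r|\lesssim B^{-1}\cD\|v\|_{L^2}$. Young's inequality concludes the proof.
\end{proof}

\subsection{The log-log law}

\begin{proposition}\label{prop:b}
In case (a), for all large $s$ we have $\cE\le b^8$ and
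\[
\frac{2\pi}{b(s)}=\log s+O(\log\log s).
\]
\end{proposition}

\begin{proof}
\textbf{Step 1.} For a small constant $\vartheta\in(0,1)$, define
\[
\mathcal J=M_B-M(Q)-\vartheta\Big(\int_0^b\beta\kappa_0(\beta)\,d\beta-b(\eps,iZ_b)_r\Big).
\]
Lemmas~\ref{lem:refined} and~\ref{lem:flux} give
\begin{equation}\label{eq:Js}
\mathcal J_s\le-cb(\cE+\Gamma_b)\quad\text{whenever }\cE\le b^8 .
\end{equation}
Indeed, for small $\vartheta$ the total coefficient of $\cD^2$ is negative. The remaining errors $b^{-1}B^{-2}$ and $|b_s|\|Z_b\|_{L^2}$ are $O(b^2(\cE+\Gamma_b))$.

Write $\mathcal J=j(b)+\mathcal R$, where
\[
j(b)=M(Q_b)-M(Q)-\vartheta\int_0^b\beta\kappa_0(\beta)\,d\beta .
\]
By \eqref{eq:e1} and Proposition~\ref{prop:Qb}(1), $j(0)=0$ and $j'(b)\sim b$. By Proposition~\ref{prop:Qb}(3), $\|(1-\varphi_B)Q_b\|_{L^2}\lesssim B^{-1/2}$. Expanding $M_B$ and using \eqref{eq:epsQ}, we find
\[
\mathcal R=\mathbf Q_B(\eps)+O(\delta\cE+e^{-2/b}).
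\]
Lemmas~\ref{lem:Hardy} and~\ref{lem:coer}, with \eqref{eq:epsQ}, now give
\begin{equation}\label{eq:R}
c\cE-Ce^{-2/b}\le\mathcal R\le Cb^{-2}e^{5/b}\cE+Ce^{-2/b}.
\end{equation}

\textbf{Step 2.} Call a time \emph{good} if $\cE\le e^{-6/b}$. Since $6<2\pi$, \eqref{eq:V} gives $b_s\ge ce^{-6/b}$ at every other time. As $b$ is bounded, there are arbitrarily large good times. Let $s_1$ be one of them, and let $[s_1,s_2)$ be the maximal interval on which $\cE<b^8$.

At a good time, \eqref{eq:R} gives $\mathcal R\le Cb^{-2}e^{-1/b}$. If $s\in[s_1,s_2)$ is not good, let $s'$ be the last good time before $s$. On $[s',s]$, the parameter $b$ increases and $\mathcal J$ decreases. Therefore
\[
\mathcal R(s)\le\mathcal R(s')\le Cb(s')^{-2}e^{-1/b(s')}\le Cb(s)^{-2}e^{-1/b(s)} .
\]
Using \eqref{eq:R} again, we obtain
\begin{equation}\label{eq:pointwise}
\cE+|\mathcal R|\lesssim b^{-2}e^{-1/b}\quad\text{on }[s_1,s_2).
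\end{equation}
This strictly improves the bound $\cE<b^8$, so $s_2=\infty$.

\textbf{Step 3.} By \eqref{eq:pointwise}, $\tilde b=j^{-1}(\mathcal J)>0$ is well defined, and $\tilde b=b+O(b^4)$. By \eqref{eq:Js} and the lower bound in Proposition~\ref{prop:Gamma},
\[
\tilde b_s\le-c\,\tilde b^{-1}e^{-2\pi/\tilde b}.
\]
Hence $\partial_se^{2\pi/\tilde b}\ge1$, and $2\pi/b\ge\log s-C$ for large $s$.

In the other direction, \eqref{eq:V} and the upper bound in Proposition~\ref{prop:Gamma} give $b_s\ge-Cb^{-31}e^{-2\pi/b}$. Hence $\partial_s(b^{33}e^{2\pi/b})\le C$, and for large $s$,
\[
\frac{2\pi}b\le\log s+33\log\frac1b+C .
\]
This implies first $1/b\lesssim\log s$, and then the claim.
\end{proof}

\begin{proof}[Finish of the proofs of Theorems~\ref{thm:main} and~\ref{thm:dich}]
By Lemma~\ref{lem:regime}, $T$ is finite. Since $\|u\|_{\dH}^2\sim1/\lambda$, case (b) is the second alternative of Theorem~\ref{thm:dich}. It cannot occur when $E_0\le0$.

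In case (a), put $\rho(s)=\log\log s/\log s$. Proposition~\ref{prop:b} and \eqref{eq:mod} give
\[
-\frac{\lambda_s}\lambda=b+O(b^4)=\frac{2\pi}{\log s}(1+O(\rho)).
\]
Thus $-\log\lambda\sim s/\log s$ and $-\partial_s(\lambda\log s)=2\pi\lambda(1+O(\rho))$. We integrate from $s$ to $\infty$, using $T-t=\int_s^\infty\lambda$ and the monotonicity of $\rho$. This gives
\[
\lambda\log s=2\pi(T-t)(1+O(\rho)).
\]
It follows that $|\log(T-t)|\sim s/\log s$, so $\log|\log(T-t)|=\log s+O(\log\log s)$. Therefore
\[
\frac1{\lambda(t)}=\frac{\log|\log(T-t)|+O(\log\log|\log(T-t)|)}{2\pi(T-t)} .
\]
Finally, $\|v-Q\|_{\cH}\lesssim b\lesssim1/\log s$. This proves \eqref{eq:conv}. Since $\|u\|_{\dH}^2=\lambda^{-1}\|v\|_{\dH}^2$, it also proves \eqref{eq:law}.
\end{proof}

\appendix

\section{Decomposition}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:dec}]
The argument is standard; compare \cite[Appendix~A]{KKP}. We use the sharp inequality
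\[
E(f)\ge\tfrac12\|f\|_{\dH}^2\big(1-M(f)/M(Q)\big).
\]
We also use the fact that optimizing sequences for the Gagliardo--Nirenberg inequality converge to $Q$ in $H^{1/2}$, up to subsequences, translations, dilations and constant factors; see \cite[Section~2]{KLR} and \cite{FL}.

Let $f_n$ be even, with $\|f_n\|_{\dH}=\|Q\|_{\dH}$, $\limsup M(f_n)\le M(Q)$ and $\limsup E(f_n)\le0$. Then $M(f_n)\to M(Q)$ and $f_n$ is an optimizing sequence. Along a subsequence, $e^{-i\gamma_n}f_n(\cdot+x_n)\to Q$ in $H^{1/2}$. Evenness gives $Q(\cdot-x_n)-Q(\cdot+x_n)\to0$, so $x_n\to0$.

The ratio $E_0/\|u(t)\|_{\dH}^2$ is negative if $E_0<0$, and it tends to zero if $T<\infty$. Hence there is $t_0<T$ such that, for $t\in[t_0,T)$, the function $u(t)$ is within $\delta$ of $Q$ in $H^{1/2}$ after a scaling and a phase rotation.

Regard the three quantities in \eqref{eq:orth} as functions of $(\lambda,b,\gamma,u)$, with the scaling moved onto the test functions. By Proposition~\ref{prop:Qb}(1), they are $C^1$, even for $u\in H^{-1/2}$. At $(1,0,0,Q)$, their Jacobian in $(\lambda,b,\gamma)$ is the invertible matrix \eqref{eq:matrix}. The implicit function theorem gives locally unique parameters with $\|\eps\|_{H^{1/2}}+|b|\le\delta$.

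Two such decompositions of the same function have nearby values of $\log\lambda$ and of $\gamma$ modulo $2\pi$, so they coincide. The local parameters therefore patch together on $[t_0,T)$. They are $C^1$ in time because $u\in C^1([0,T);H^{-1/2})$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AT} C.~J. Amick and J.~F. Toland, Uniqueness and related analytic properties for the Benjamin--Ono equation---a nonlinear Neumann problem in the plane, \emph{Acta Math.} 167 (1991), 107--126.

\bibitem{FL} R.~L. Frank and E. Lenzmann, Uniqueness of non-linear ground states for fractional Laplacians in $\mathbb R$, \emph{Acta Math.} 210 (2013), 261--318.

\bibitem{KKP1} T. Kim, S. Kwon and J. Park, Blow-up construction and instability for mass-critical half-wave equation with slightly superthreshold mass, preprint, 2025.

\bibitem{KKP} T. Kim, S. Kwon and J. Park, A log-log upper bound on blow-up rates for the mass-critical half-wave equation, arXiv:2607.28192.

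\bibitem{KLR} J. Krieger, E. Lenzmann and P. Rapha\"el, Nondispersive solutions to the $L^2$-critical half-wave equation, \emph{Arch. Ration. Mech. Anal.} 209 (2013), 61--129.

\bibitem{KS} M.~D. Kruskal and H. Segur, Asymptotics beyond all orders in a model of crystal growth, \emph{Stud. Appl. Math.} 85 (1991), 129--181.

\bibitem{KK} B. Kwak and S. Kwon, A universal bound on the blow-up rate for the focusing mass-critical nonlinear Schr\"odinger equation, arXiv:2602.21968.

\bibitem{Lan} Y. Lan, Blow-up dynamics for $L^2$-critical fractional Schr\"odinger equations, \emph{Int. Math. Res. Not. IMRN} (2022).

\bibitem{MR03} F. Merle and P. Rapha\"el, Sharp upper bound on the blow-up rate for the critical nonlinear Schr\"odinger equation, \emph{Geom. Funct. Anal.} 13 (2003), 591--642.

\bibitem{MR04} F. Merle and P. Rapha\"el, On universality of blow-up profile for $L^2$ critical nonlinear Schr\"odinger equation, \emph{Invent. Math.} 156 (2004), 565--672.

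\bibitem{MR05} F. Merle and P. Rapha\"el, The blow-up dynamic and upper bound on the blow-up rate for critical nonlinear Schr\"odinger equation, \emph{Ann. of Math.} 161 (2005), 157--222.

\bibitem{MR06} F. Merle and P. Rapha\"el, On a sharp lower bound on the blow-up rate for the $L^2$ critical nonlinear Schr\"odinger equation, \emph{J. Amer. Math. Soc.} 19 (2006), 37--90.

\bibitem{Park} J. Park, Finite-time blow-up for the mass-critical half-wave equation with negative energy, arXiv:2607.28194.

\bibitem{Per} G. Perelman, On the formation of singularities in solutions of the critical nonlinear Schr\"odinger equation, \emph{Ann. Henri Poincar\'e} 2 (2001), 605--673.

\bibitem{Ra} P. Rapha\"el, Stability of the log-log bound for blow up solutions to the critical non linear Schr\"odinger equation, \emph{Math. Ann.} 331 (2005), 577--609.

\bibitem{Zhao} Y. Zhao, Construction of strongly interacting two-bubble blow-up solutions for the mass-critical fractional Schr\"odinger equations, arXiv:2612.03095.

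\end{thebibliography}

\end{document}
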